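# Kakutani classes without smooth models, and non-realizability of the generic transformation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a zero-entropy Kakutani class, no member of which is a factor of a $C^{1+\alpha}$ diffeomorphism of a compact manifold with an absolutely continuous invariant probability. We also show that the generic measure-preserving transformation is not such a factor, and neither is a certain two-point extension of an irrational rotation. This answers questions of F. Rodriguez Hertz. The proofs combine a hierarchy of words with a Markov approximation theorem for smooth systems; the last two results also use repetition of words, as in the Foreman–Weiss circular construction.

## 1. Introduction

A *system* is an invertible measure-preserving transformation of a standard probability space. Two ergodic systems are *Kakutani equivalent* if they have isomorphic first-return maps to sets of positive measure.

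Call $(M,\mu,f)$ *smooth* if $M$ is a compact manifold, possibly with boundary, $f$ is a $C^{1+\alpha}$ diffeomorphism for some $\alpha\in(0,1]$, and $\mu$ is an invariant probability that is absolutely continuous with respect to volume. We assume neither ergodicity nor any regularity of the density. Call a system *unrealizable* if it is not a factor of any smooth system.

### Questions and earlier results

Rodriguez Hertz [B+, §5.1] asked the following.

1. Can one assign to every finite-entropy system, in a Borel way, a Kakutani equivalent volume-preserving diffeomorphism of a torus?
2. If a system has a smooth model up to Kakutani equivalence, does it have one up to isomorphism?

Question 1 relaxes the notion of equivalence in von Neumann's smooth realization problem. For that problem he also suggested restricting to K-automorphisms. Foreman and Weiss note that the realizable transformations are either meager or comeager [FW1, §3.2]. They also raise the possibility that every ergodic zero-entropy system is a factor of a smooth one [FW1, §1].

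The classical obstruction valid in all dimensions is finite entropy [Ku]. It is the only obstruction if singular measures are allowed [LT]. Anosov and Katok [AK] and Foreman and Weiss [FW1, FW2] realized large classes of zero-entropy systems. Benhenda [Be] realized uncountably many Kakutani classes. Gerber and Kunde [GK] showed that Kakutani equivalence of smooth systems is not Borel.

I also recall a 2026 announcement by OpenAI of a zero-entropy system not isomorphic to any $C^\infty$ diffeomorphism preserving a smooth positive density. I cannot confirm that reference and have not seen a proof. I do not use it, and I claim no priority for that statement. The theorems below go beyond it: they treat whole Kakutani classes, generic transformations, factors, $C^{1+\alpha}$ regularity and arbitrary densities.

### New results

**Theorem A.** There is an ergodic zero-entropy system $T$ such that every ergodic system Kakutani equivalent to an ergodic extension of $T$ is unrealizable.

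So Question 1 has a negative answer, even without the Borel requirement. Every ergodic positive-entropy system is Kakutani equivalent to a K-automorphism [OS]. Applying this to the product of $T$ with a finite-entropy Bernoulli shift gives a finite-entropy K-automorphism whose whole Kakutani class is unrealizable.

**Theorem B.** The unrealizable transformations are comeager in the group of Lebesgue-measure-preserving transformations of $[0,1)$, with the weak topology.

**Theorem C.** There is an unrealizable ergodic two-point extension of an irrational rotation. It is a circular system in the sense of Foreman and Weiss.

An ergodic finite extension of an irrational rotation is Kakutani equivalent to that rotation [ORW]. So Question 2 also has a negative answer.

### Method

The key idea of [FW2] is that a hierarchy of words can be rewritten on a different clock, using repetitions and spacers. Since every address in the hierarchy is repeated equally often, the statistics of the words are unchanged. Foreman and Weiss use this to carry structure into the smooth category. In Theorems B and C we use such repetitions to carry an obstruction.

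We prove one obstruction for a hierarchy written on a general clock (Proposition 5). We then use three clocks: a return-time clock for Theorem A, plain repetition for Theorem B, and the Foreman–Weiss circular operator for Theorem C.

The smooth input is Theorem 1. Its determinant estimate adapts the argument for log-Hölder continuity of the density of states [CS]. Inverting the linearized orbit equation is a standard device in shadowing; see [Ti]. Our notion of memory is a version of Wyner's common information [Wy].

Logarithms are to base 2.

## 2. Smooth systems have short memory at most scales

Fix a smooth system. Let $M'$ be $M$, or its double if $M$ has boundary. Embed $M'$ in $\mathbb R^d$ and let $\rho$ be the nearest-point retraction of a tubular neighborhood. Extend $f$ to a $C^{1+\alpha}$ map $M'\to\mathbb R^d$. Choose a compactly supported $C^{1+\alpha}$ map $g:\mathbb R^d\to\mathbb R^d$ equal to $f\circ\rho$ near $M'$.

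Let $\nu$ be the law of $z=x+v$, where $x$ has law $\mu$ and $v$ is uniform in a small normal ball at $x$. Take the radius so small that $g=f\circ\rho$ near $z$ and $\|D\rho(z)|_{T_xM}-\mathrm{Id}\|\le 1/2$. Then $\nu$ is compactly supported and absolutely continuous on $\mathbb R^d$, and $g^tz=f^tx$ for $t\ge1$. Constants $C$ depend only on the system and the choices made in this setup.

Let $\mathcal D_k$ be the partition of $\mathbb R^d$ into dyadic cubes of side $2^{-k}$, all translated by one common vector. Let $N_k$ be the closed $4^{-k}$-neighborhood of their faces. For a uniformly random translation in $[0,1]^d$, a given point lies in $N_k$ with probability at most $2d2^{-k}$. Hence $\sum_k2^{k/2}(\mu+\nu)(N_k)$ has finite mean, and we may fix a translation with
$$(\mu+\nu)(N_k)\le C2^{-k/2}\quad\text{for all }k.\tag{1}$$
We call the $\mathcal D_k$ *grid partitions*. They increase and generate the Borel sets.

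A random string $Y_1\dots Y_L$ has *memory at most $s$* if, for each $t$, the strings $Y_1\dots Y_t$ and $Y_{t+1}\dots Y_L$ are conditionally independent given some random variable with at most $2^s$ values.

**Theorem 1.** For every grid partition $Q$ there are a nonincreasing integrable function $\kappa$ on $(0,\infty)$ and a function $\eta$, with $\eta(s)\to0$ as $s\to\infty$, such that the following holds. For all $L$ and $s$, the name $(Q(f^tx))_{1\le t\le L}$, with $x$ of law $\mu$, is within total variation distance
$$L\kappa(s)+\eta(s)$$
of a random string of memory at most $s$.

*Proof.* For $\mathbf z=(z_0,\dots,z_L)\in(\mathbb R^d)^{L+1}$ put
$$F(\mathbf z)=(z_{t+1}-g(z_t))_{0\le t<L},\qquad \Gamma(\mathbf z)=(z_0,F(\mathbf z)).$$
The map $\Gamma$ is a $C^1$ diffeomorphism with Jacobian 1. Write $o_\xi(z)=\Gamma^{-1}(z,\xi)$ for the pseudo-orbit starting at $z$ with errors $\xi$. Let $B_L(z)=DF(o_0(z))$, and let $\sigma_L(z)$ be the least of its $dL$ singular values.

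**Step 1: small singular values are rare.** For $x\in M$, let $m_L(n,x)$ count the singular values of $B_L(x)$ that are at most $2^{-n}$.

Deleting the first $d$ columns of $B_L$ leaves a unitriangular matrix. By the Cauchy–Binet formula, the product of the singular values is therefore at least 1. Each is at most $1+\sup\|Dg\|$. It follows that $\sum_{n\ge1}m_L(n,x)\le CL$. By Fatou's lemma, the nonincreasing sequence
$$\kappa_0(n)=\liminf_{L\to\infty}\frac1L\int m_L(n,x)\,d\mu$$
is summable.

For $L'>L$, the matrix $B_{L'}(x)$ contains the matrices $B_L(f^{i(L+1)}x)$, $0\le i<\lfloor L'/(L+1)\rfloor$, as groups of rows with disjoint column supports. The min–max principle for $B_{L'}B_{L'}^{\mathsf T}$ gives
$$m_{L'}(n,x)\ge\sum_i m_L(n,f^{i(L+1)}x).$$
Integrating and letting $L'\to\infty$ yields
$$\mu\{\sigma_L\le2^{-n}\}\le(L+1)\kappa_0(n).\tag{2}$$

For $z=x+v$ as above, $D\rho(x)=D\rho(z)R$ for a matrix $R$ of norm at most 2. Thus $B_L(x)=B_L(z)\operatorname{diag}(R,\mathrm{Id},\dots,\mathrm{Id})$, and so $\sigma_L(z)\ge\sigma_L(x)/2$.

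**Step 2: small errors barely change the law of the name.** Let $n$ be large and $L\le n^2$. Put $k=\lceil2/\alpha\rceil n$ and $\delta=2^{-2k-2n}$. Then $\mathcal D_k$ refines $Q$.

Let $G$ be the set of $z\in\operatorname{supp}\nu$ such that $\sigma_L(z)\ge2^{-n-1}$ and $g^tz\notin N_k$ for $0\le t\le L$. By (1) and (2),
$$\nu(G^c)\le(L+1)(\kappa_0(n)+C2^{-n}).\tag{3}$$

Fix $\xi\in[-\delta,\delta]^{dL}$. A *box* is a product of $L+1$ open cubes of $\mathcal D_k$. Consider a box $\mathbf C$ containing $o_0(z^*)$ for some $z^*\in G$. Let $B=B_L(z^*)$, and let $\Pi$ be the orthogonal projection onto $\ker B$. The linear map $\Phi=(\Pi,B)$, with values in $\ker B\times\mathbb R^{dL}$, is invertible, and $\|\Phi^{-1}\|\le2^{n+1}$.

On $\mathbf C$ we have $\|DF-B\|\le C2^{-k\alpha}\le C2^{-2n}$. Hence $\Psi=\Phi^{-1}\circ(\Pi,F)$ satisfies
$$\|D\Psi-\mathrm{Id}\|\le C2^{-n}\le\tfrac12\quad\text{on }\mathbf C.$$
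Since $\mathbf C$ is convex, $\Psi$ is a diffeomorphism of $\mathbf C$ onto its image.

Let $\mathbf C'$ consist of the points at distance more than $4^{-k}$ from the complement of $\mathbf C$. For $\mathbf z\in\mathbf C'$, the contraction principle shows that $\Psi(\mathbf C)$ contains the ball of radius $4^{-k}/2$ about $\Psi(\mathbf z)$. Also $|\Phi^{-1}(0,\xi)|\le2^{n+1}\sqrt{dL}\,\delta<4^{-k}/2$. We can therefore define an injective $C^1$ map $\Theta:\mathbf C'\to\mathbf C$ by
$$\Psi(\Theta\mathbf z)=\Psi(\mathbf z)+\Phi^{-1}(0,\xi).$$
It satisfies $F\circ\Theta=F+\xi$ and $\det D\Theta=1+O(L2^{-n})$.

In the coordinates $\Gamma$, the map $\Theta$ has the form $(z,e)\mapsto(\theta(z,e),e+\xi)$. So $\theta(z):=\theta(z,0)$ also has Jacobian $1+O(L2^{-n})$, and $o_\xi(\theta z)$ lies in the same box as $o_0(z)$.

Doing this in each such box defines $\theta$ on all of $G$. It is injective, because $o_\xi(\theta z)$ determines the box. It moves points by at most $\sqrt d\,2^{-k}$.

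Approximate the density of $\nu$ in $L^1$ by a compactly supported continuous function, and change variables. This gives
$$\nu(\theta A)\ge\nu(A)-\eta_0(n)\quad\text{for all Borel }A\subset G,$$
where $\eta_0(n)\to0$ is independent of $A$, $\xi$ and $L\le n^2$. Take $A$ to be the set of points of $G$ whose name lies in a given set of strings. We conclude that the $Q$-names of $o_0(z)$ and $o_\xi(z)$, for $z$ of law $\nu$, are within total variation distance $\nu(G^c)+\eta_0(n)$.

**Step 3: random errors.** The same bound holds when $\xi$ is uniform on $[-\delta,\delta]^{dL}$ and independent of $z$. The pseudo-orbit is then the Markov chain $z_{t+1}=g(z_t)+\xi_t$.

Replace $g$ by its rounding $\bar g$ to the lattice $2^{-n}\delta\mathbb Z^d$. Each transition law changes by at most $d2^{-n}$ in total variation, so the path law changes by at most $Ld2^{-n}$. In the new chain, $(z_0,\dots,z_t)$ and $(z_{t+1},\dots,z_L)$ are conditionally independent given $\bar g(z_t)$. Since $g$ is bounded, this variable has at most $2^{C_1n}$ values, for a constant $C_1$.

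For large $s$, take $n=\lfloor s/C_1\rfloor$, $\eta(s)=\eta_0(n)$ and
$$\kappa(s)=2\kappa_0(n)+C2^{-n}+n^{-2}.$$
For $L\le n^2$ the claim follows from (3). For $L>n^2$ it is trivial. For the remaining bounded range of $s$, let $\kappa$ be a large constant. ∎

## 3. Hierarchies of words

**Lemma 2.** Let $|W|=2^h$, where $h\ge2$ and $0\le I\le h$ are integers. There are a set $W'$ of size $2^{2h-I}$ and two $2^{h-I}$-to-one maps $w\mapsto w^-$ and $w\mapsto w^+$ from $W'$ to $W$ such that, for all $A,B\subset W$,
$$e(A,B):=\#\{w:w^-\in A,\ w^+\in B\}\le\tfrac32\,2^{-I}|A||B|+4h(|A|+|B|).\tag{4}$$

*Proof.* Let $N=2^h$. Choose $D=2^{h-I}$ independent uniform permutations $\pi_i$ of $W$. Put $W'=W\times\{1,\dots,D\}$, with $(u,i)^-=u$ and $(u,i)^+=\pi_i(u)$. For $c>0$,
$$\mathbb E(1+c)^{|\pi_iA\cap B|}=\sum_{S\subset A}c^{|S|}\,\mathbb P(\pi_iS\subset B)\le\exp(c|A||B|/N).$$
Take $1+c=\exp(1/2)$, so that $c<3/4$. Then $\mathbb E\exp(e(A,B)/2)\le\exp(\frac34 2^{-I}|A||B|)$. By Markov's inequality, (4) fails for a given pair with probability at most $N^{-2(|A|+|B|)}$. The sum over nonempty $A,B$ is at most $(N-1)^{-2}<1$. ∎

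We think of $w\in W'$ as a word with halves $w^-$ and $w^+$. Different words may have the same halves.

For integers $b\ge J\ge4$, a *$(J,b)$-hierarchy* is a sequence of sets $W_0,\dots,W_J$ with $|W_j|=2^{h_j}$, each obtained from the preceding one by Lemma 2, where
$$h_j=b2^j(2J-j),\qquad I_j=2h_j-h_{j+1}=b2^{j+1}.$$
For $j<J$ we have
$$h_j\ge32,\qquad JI_j/2\le h_j\le JI_j,\qquad 8/5\le h_{j+1}/h_j\le2.\tag{5}$$
Repeatedly taking halves expands $w\in W_J$ into a string of $2^{J-j}$ elements of $W_j$. If $w$ is uniform, so is every entry of this string.

Fix a countable alphabet. A *decoder* for $W_j$ assigns to each finite string $y$, possibly empty, a ranking of $W_j$ by $1,\dots,|W_j|$. The *cost* $U(w|y)\in[0,h_j]$ is the logarithm of the rank of $w$.

**Lemma 3.** Given a decoder for $W_j$, there is a decoder for $W_{j+1}$ with the following property. For every $w\in W_{j+1}$ and every factorization $y=y^-y^+$, writing $U^\pm=U(w^\pm|y^\pm)$,
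$$U(w|y)\le\max(U^-+U^+-I_j,\ U^-,\ U^+)+\log(|y|+1)+5\log h_j.\tag{6}$$

*Proof.* Write $h=h_j$ and $I=I_j$. Define the score of $w$ as the minimum of $2^{\max(U^-+U^+-I,\,U^-,\,U^+)}$ over the factorizations of $y$. Rank words by increasing score.

We count the words of score at most $s$. Classify them by a minimizing factorization and by the integers $a^\pm=\lceil U^\pm\rceil$. There are at most $(|y|+1)(h+1)^2$ classes. In a nonempty class, $2^{a^\pm}\le2s$ and $2^{a^-+a^+-I}\le4s$. Apply (4) to the first $2^{a^-}$ words ranked by $y^-$ and the first $2^{a^+}$ ranked by $y^+$. The class has at most $6s+16hs$ members. The total is at most $(|y|+1)h^5s$, which gives (6). ∎

Given a decoder for $W_j$, let $\mathcal L(y)=\{u\in W_j:U(u|y)\le I_j/4\}$. For $Z\subset W_j$, say that a string *shows a word outside $Z$* if it has adjacent substrings $y^-,y^+$, possibly empty, such that some $w\in W_{j+1}$ has
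$$w^-\in\mathcal L(y^-)\setminus Z\quad\text{and}\quad w^+\in\mathcal L(y^+)\setminus Z.$$

**Lemma 4.** Write $h=h_j$ and $I=I_j$. Let $Y$ be a random string of length $L$ and memory at most $s$. There is $Z\subset W_j$ with $|Z|\le2(L+1)^32^{s+5I/4}$ such that $Y$ shows a word outside $Z$ with probability at most $10h(L+1)^32^{-I/2}$.

*Proof.* There are at most $(L+1)^3$ placements of two adjacent substrings $Y^-,Y^+$. Fix one, and condition on a value of the memory variable at their common boundary. Let $p^\pm(u)$ be the conditional probability that $u\in\mathcal L(Y^\pm)$. Then $\sum_up^\pm(u)\le2^{I/4}$.

Put $u$ in $Z$ if $p^\pm(u)>2^{-I}$ for some sign, placement and value. This gives the bound on $|Z|$.

For a fixed placement and value, let $A^\pm_t=\{u\notin Z:p^\pm(u)>t\}$. By conditional independence and (4), the expected number of words shown at this placement is
$$\int_0^{2^{-I}}\!\!\int_0^{2^{-I}}e(A^-_t,A^+_{t'})\,dt\,dt'\le\tfrac32\,2^{-I/2}+8h2^{-3I/4}\le10h2^{-I/2}.$$
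Average over values and sum over placements. ∎

## 4. An obstruction on a general clock

Fix a smooth system and a grid partition $Q$. Consider jointly distributed random variables: a uniform word $w\in W_J$, a point $x\in M$, and integers $0=t_0\le t_1\le\dots\le t_{2^J}$.

For $0\le k<2^{J-j}$, the $k$th *$j$-block* is the time interval $[t_{k2^j},t_{(k+1)2^j})$. Its *label* is the $k$th entry of the expansion of $w$ in $W_j$. Its *name* is the string of symbols $Q(f^tx)$ along the interval. Its *cost*, for a given decoder, is the cost of its label given its name. A *random $j$-block* is obtained by choosing $k$ uniformly and independently. Its label is uniform on $W_j$.

These data form a *readable $K$-copy of scale $\Lambda\ge1$* of the hierarchy if:

- **(C1)** For every Borel $E\subset M$, $\ \mathbb E\,\#\{0\le t<t_{2^J}:f^tx\in E\}\le K\Lambda2^J\mu(E)$.
- **(C2)** For every $j$, a random $j$-block has length in $[\Lambda2^{j-1},\Lambda2^{j+1}]$ with probability at least $3/4$.
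- **(C3)** For some decoder for $W_0$, a random $0$-block has mean cost at most $h_0/1000$.

**Proposition 5.** Fix the smooth system, $Q$ and $K\ge1$. There is no sequence of $(J,b)$-hierarchies with $J\to\infty$ that have readable $K$-copies of scales $\Lambda=o(J^2b)$.

*Proof.* Suppose there is. All limits are taken along the sequence. We may assume $K\Lambda\le b^3$. By (C1) with $E=M$, a random $j$-block has mean length at most $b^32^j$. Build decoders at all levels from (C3) and Lemma 3.

**Step 1: at half of the levels, labels usually lie in the lists $\mathcal L$.** Normalize the cost of a $j$-block by dividing by $b2^j$. Let $u$ be the normalized cost of a random $(j+1)$-block, and let $u^\pm$ be those of its halves. By (6),
$$u\le u^*+\epsilon_j,\qquad u^*=\tfrac12\bigl(u^-+u^+-\min(2,u^-,u^+)\bigr).$$
By Jensen's inequality, the nonnegative errors $\epsilon_j$ satisfy
$$\sum_j\mathbb E\epsilon_j\le\sum_j\frac{\log(b^32^{j+1}+1)+5\log(b^22^{j+1})}{b2^{j+1}}=o(1).$$

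Let $\phi(t)=t+\max(t-\frac14,0)$. This function is convex, with slopes between 1 and 2. We claim that
$$\phi(u^*)\le\frac{\phi(u^-)+\phi(u^+)}2-\frac1{16}\,\mathbf 1\{\max(u^-,u^+)>\tfrac12\}.\tag{7}$$
Without the last term, this follows from monotonicity and convexity. If $\min(u^-,u^+)\ge1/8$, then $u^*$ is at least $1/16$ below the mean of $u^\pm$, which gives (7). In the remaining case we may assume $u^+<1/8$ and $u^->1/2$. Then the gap in the convexity inequality is $1/8-u^+/2>1/16$, and (7) again holds.

Let $p_j=\mathbb P(\max(u^-,u^+)>1/2)$. A random half of a random $(j+1)$-block is a random $j$-block, so the expectations in (7) telescope. At level 0, the mean of $\phi$ is at most $4J/1000$ by (C3). Therefore
$$\sum_{j<J}p_j\le\frac{64J}{1000}+o(1)\le\frac J8 .$$
At least $J/2$ levels have $p_j\le1/4$. Normalized cost $1/2$ means cost $I_j/4$. So at these levels, with probability at least $3/4$, both halves have their labels in the lists of their names.

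**Step 2: one of these levels has short memory.** Put
$$s_j=Jb2^{j-1}=JI_j/4,\qquad \ell_j=\lceil\Lambda2^{j+2}\rceil,\qquad L_j=2\ell_j\le10\Lambda2^j.$$
Since $\kappa$ is nonincreasing and $s_{j+1}=2s_j$, we have $\sum_js_j\kappa(s_j)\le2\int\kappa$. Hence
$$\sum_{j<J}L_j\kappa(s_j)\le\frac{40\Lambda}{Jb}\int\kappa=o(J).$$
Choose $j$ with $p_j\le1/4$ and $L_j\kappa(s_j)=o(1)$. Since $s_j\to\infty$, Theorem 1 puts the $Q$-name of length $L_j$ within $o(1)$ of a string of memory at most $s_j$.

Apply Lemma 4 to that string. We have $I_j\to\infty$, $L_j\le10I_j^3$ and $h_j\le I_j^2$. By (5), $s_j+5I_j/4-h_j\le-I_j$ once $J\ge9$. We obtain a set $Z$ with $|Z|/|W_j|=o(1)$ such that
$$E=\{x'\in M:(Q(f^tx'))_{1\le t\le L_j}\text{ shows a word outside }Z\}$$
satisfies $\mu(E)=o(1)$.

**Step 3: contradiction.** Call a $(j+1)$-block *good* if its length is in the range (C2) and the labels of both halves lie in their lists and outside $Z$. A random block is good with probability at least
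$$1-\tfrac14-\tfrac14-2|Z|/|W_j|\ge\tfrac13.$$

A good block has length between $\Lambda2^j$ and $\ell_j$. If $t$ lies in it, then the whole block lies in $[t-\ell_j+1,t+\ell_j]$, so $f^tx\in f^{\ell_j}E$. Applying (C1) to $f^{\ell_j}E$ gives
$$\tfrac13\,2^{J-j-1}\Lambda2^j\le K\Lambda2^J\mu(E).$$
Thus $\mu(E)\ge1/(6K)$, a contradiction. ∎

## 5. Proof of Theorem A

### The system

Put $J_m=4^m$, $b_1=8$ and $b_{m+1}=2^{J_m-3}b_m$. Then $b_m\ge J_m$, and the top set of a $(J_m,b_m)$-hierarchy has the size of the bottom set of a $(J_{m+1},b_{m+1})$-hierarchy. Join these hierarchies into one sequence $(W_i)_{i\ge0}$, and now write $h_i=\log|W_i|$.

The $m$th hierarchy starts at level $i_m=J_1+\dots+J_{m-1}$, and $b_m=2^{i_m}8^{2-m}$. Hence
$$h_{i_m}/2^{i_m}=128\cdot2^{-m}\to0,\qquad J_m^2b_m/2^{i_m}=64\cdot2^m\to\infty.\tag{8}$$

Let $X$ consist of the sequences $(w_i,a_i)_{i\ge0}$, with $w_i\in W_i$ and $a_i\in\{0,1\}$, such that $w_i=w_{i+1}^-$ if $a_i=0$ and $w_i=w_{i+1}^+$ if $a_i=1$. Give $X$ the measure for which each tuple $(w_i,a_0,\dots,a_{i-1})$ is uniform. Let $\mathcal P_i$ be the partition determined by this tuple.

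The map $T$ adds 1 to the dyadic integer $(a_i)$. If $a_k$ was the first zero digit, it keeps $w_i$ for $i>k$ and recomputes the other words. The atoms of $\mathcal P_i$ form $|W_i|$ columns for $T$, of height $2^i$ and equal width. These partitions increase and generate, and $T$ preserves the measure.

Counting names gives $h(T,\mathcal P_i)\le h_i/2^i$. So $T$ has zero entropy by (8).

Suppose an invariant set has measure $a\in(0,1/2]$. Its conditional probability given $\mathcal P_i$ is constant along columns. It is therefore a limit in measure of sets $\{w_i\in A_i\}$, with $A_i\subset W_i$. Comparing levels $i$ and $i+1$, the proportion of words of $W_{i+1}$ with exactly one half in $A_i$ tends to 0. Thus $e(A_i,A_i)/|W_{i+1}|\to a$. But by (4) and (5), this ratio is at most
$$\tfrac32(|A_i|/|W_i|)^2+8h_i2^{h_i-h_{i+1}}\longrightarrow\tfrac32a^2<a.$$
So $T$ is ergodic.

### The clock

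Let $T'$ be an ergodic extension of $T$. Suppose an ergodic factor $S$ of a smooth system $(M,\mu,f)$ has a first-return map $S_{B_0}$ isomorphic to a first-return map $T'_A$. Let $B\subset M$ be the preimage of $B_0$. Almost every $f$-orbit meets $B$, and $T'_A$ is a factor of $f_B$.

Let $(\Omega,\mathbb P,R)$ be the normalized tower over $f_B$ whose height is the lifted return time of $T'$ to $A$. It is an extension of $T'$, so $w_i$ and $a_i$ are functions on $\Omega$. Identify $B$ with its base.

Let $\tau(\omega)$ be the $f$-return time to $B$ if $\omega\in B$, and 0 otherwise. Put $\tau_n=\sum_{k<n}\tau\circ R^k$. Let $x(\omega)$ be the first point of $B$ among $\omega,R\omega,\dots$. Then
$$x(R^n\omega)=f^{\tau_n(\omega)}x(\omega).$$
With $\lambda=\mathbb P(B)/\mu(B)$, Kac's formula gives $\int\sum_{0\le t<\tau}\mathbf 1_E(f^tx)\,d\mathbb P=\lambda\mu(E)$.

Let $\mathbb P_i$ be $\mathbb P$ conditioned on $\{a_0=\dots=a_{i-1}=0\}$. The first $2^i$ translates of this set partition $\Omega$, so
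$$\int\sum_{0\le t<\tau_{2^i}}\mathbf 1_E(f^tx)\,d\mathbb P_i=\lambda2^i\mu(E).\tag{9}$$

The function $\tau$ has mean $\lambda$. It is measurable with respect to the ergodic factor $T'$, because the return time to $B$ is lifted from $B_0$. By the two-sided ergodic theorem, the average of $\tau$ along the level-$i$ column through $\omega$ tends to $\lambda$ almost surely. Therefore
$$\mathbb P_i\bigl(\lambda2^{i-1}\le\tau_{2^i}\le\lambda2^{i+1}\bigr)\to1.\tag{10}$$

### One partition reads all high levels

For a grid partition $Q$, let $y_i=(Q(f^tx))_{0\le t<\tau_{2^i}}$. Given a decoder at some level, define decoders at all higher levels by Lemma 3. Put $v_i=U(w_i|y_i)/h_i\in[0,1]$, and let $\|v_i\|$ be its norm in $L^2(\mathbb P_i)$.

Under $\mathbb P_{i+1}$, put $v^-=v_i$ and $v^+=v_i\circ R^{2^i}$. Divide (6) by $h_{i+1}=2h_i-I_i$. Since $U^-+U^+\le2h_i$, the first term of the maximum becomes at most $(v^-+v^+)/2$. By (5), the other two become at most $v^\pm/\sqrt2$. Hence
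$$v_{i+1}\le\sqrt{\frac{(v^-)^2+(v^+)^2}2}+\frac{\log(|y_{i+1}|+1)+5\log h_i}{h_{i+1}}.$$
The square root has $L^2(\mathbb P_{i+1})$-norm $\|v_i\|$. Also $\log(|y|+1)\le i+1+2\sqrt{|y|/2^{i+1}}$, and $|y_{i+1}|$ has mean $\lambda2^{i+1}$ by (9). Minkowski's inequality gives
$$\|v_{i+1}\|\le\|v_i\|+\gamma_i,\qquad \gamma_i=\frac{i+1+2\sqrt\lambda+5\log h_i}{h_{i+1}}.$$
The numbers $\gamma_i$ are summable by (5), and do not depend on $Q$.

Using (10), fix $i_*$ with $\sum_{i\ge i_*}\gamma_i<10^{-4}$ and $\mathbb P_{i_*}(\tau_{2^{i_*}}=0)<10^{-7}$. When $\tau_{2^{i_*}}(\omega)>0$, the point $x(\omega)$ lies in the same level-$i_*$ column as $\omega$. So $w_{i_*}(\omega)$ is then a measurable function of $x(\omega)\in M$.

For a sufficiently fine grid partition $Q$, the first symbol of $y_{i_*}$ therefore predicts $w_{i_*}$ with total failure probability below $2\cdot10^{-7}$. Rank the predicted word first. Then $\|v_{i_*}\|<5\cdot10^{-4}$, and so
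$$\|v_i\|<10^{-3}\quad\text{for all }i\ge i_*.\tag{11}$$

### Conclusion

For large $m$, draw $\omega$ from $\mathbb P_{i_{m+1}}$ and put
$$w=w_{i_{m+1}}(\omega),\qquad x=x(\omega),\qquad t_k=\tau_{k2^{i_m}}(\omega).$$
The label and name of a random $j$-block have the law of $(w_i,y_i)$ under $\mathbb P_i$, where $i=i_m+j$. By (9), (10) and (11), this is a readable $1$-copy of the $m$th hierarchy, of scale $\Lambda=\lambda2^{i_m}$. By (8), $\Lambda=o(J_m^2b_m)$. This contradicts Proposition 5. ∎

## 6. Repetition clocks

For a $(J,J)$-hierarchy, identify $W_0$ with $\{0,1\}^{h_0}$, where $h_0=2J^2$. Each $w\in W_J$ then expands to a binary string $\beta(w)$ of length $n_J=h_02^J$.

Fix a system $S$, a finite partition $P$ and $c\in(0,1]$. A *$(J,r)$-tower* consists of two $P$-strings $v_0,v_1$ and sets $B_w$, $w\in W_J$, of equal measure, such that:

- $v_0$ and $v_1$ have the same length, at most $r$, and differ in at least $cr$ places;
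- the sets $S^tB_w$, for $w\in W_J$ and $0\le t<rn_J$, are pairwise disjoint and have total measure at least $c$;
- for $y\in B_w$ and $0\le k<n_J$, the $P$-name of $S^{kr}y$ begins with $v_{\beta(w)_k}$.

**Lemma 6.** If, for fixed $P$ and $c$, a system has $(J,r)$-towers with $J/r\to\infty$, then it is unrealizable.

*Proof.* Otherwise, lift $P$ and the towers to a smooth system. Choose $w$ uniformly, and choose $x$ according to $\mu$ conditioned on $B_w$. Put $\Lambda=rh_0$ and $t_k=k\Lambda$. Then (C1) holds with $K=1/c$, (C2) is immediate, and $\Lambda/J^3=2r/J\to0$.

For (C3), fix a small $\epsilon>0$. Choose a grid partition $Q$ and a $Q$-measurable partition $P'$ with $\mu(P\ne P')\le c^2\epsilon^2/2$. Guess each bit by whichever of $v_0,v_1$ is closer to the corresponding $P'$-name. A wrong guess requires at least $cr/2$ visits to $\{P\ne P'\}$. By (C1), the expected fraction of wrong bits is at most $\epsilon^2$.

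Rank $W_0$ by Hamming distance from the guessed string. With probability at least $1-\epsilon$, a random $0$-block has at most $\epsilon h_0$ wrong bits. Its cost is then at most $H(\epsilon)h_0$, where $H$ is the binary entropy function. So the mean cost is at most $(H(\epsilon)+\epsilon)h_0$. For small $\epsilon$ this gives (C3), with $Q$ independent of the tower. Proposition 5 gives a contradiction. ∎

### Proof of Theorem B

Let $P$ be the partition of $[0,1)$ into halves, and let $c=1/2$. By Lemma 6, it suffices to prove the following. For every integer $N\ge4$, each nonempty open set $\mathcal O$ has a nonempty open subset whose members have a $(J,r)$-tower with $J=Nr$.

By Halmos's weak approximation theorem [Ha], there are a cyclic ordering $(D_i)_{i\in\mathbb Z/q}$ of the dyadic intervals of some length $1/q\le1/2$, and an $\epsilon>0$, such that
$$\sum_i\operatorname{Leb}(SD_i\,\triangle\, D_{i+1})<\epsilon\quad\Longrightarrow\quad S\in\mathcal O.$$
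Let $u_i$ be the $P$-symbol of $D_i$. The two symbols occur equally often. Averaging over shifts gives an $a$ with $u_{i+a}\ne u_i$ for at least $q/2$ values of $i$.

Choose a multiple $r$ of $q$ with $2/r<\epsilon$. The repeated words $v_0=(u_t)_{0\le t<r}$ and $v_1=(u_{t+a})_{0\le t<r}$ differ in at least $r/2$ places. Put $J=Nr$.

On $W_J\times(\mathbb Z/rn_J)\times[0,1)$, with the uniform measure, let $S_0$ add 1 to the middle coordinate. Give $(w,t,y)$ the color
$$t+a\,\beta(w)_{\lfloor t/r\rfloor}\pmod q .$$
Each color has measure $1/q$. Identify this space with $[0,1)$ so that color $i$ becomes $D_i$. Outside a set of measure at most $1/r$, the map $S_0$ increases the color by 1. Hence $S_0\in\mathcal O$.

Let $B_w^0=\{w\}\times\{0\}\times[0,1)$. For all $S$ in a neighborhood of $S_0$, each set
$$\bigcap_{0\le t<rn_J}S^{-t}S_0^tB_w^0$$
has more than half the measure of $B_w^0$. Choose inside it a set $B_w$ with exactly half the measure of $B_w^0$. These sets form a $(J,r)$-tower for $S$. ∎

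### Proof of Theorem C

We recall the circular construction. Start with $p_0=0$, $q_0=1$, and the letters $0,1$ as the 0-words. Given $k_n$ and $l_n$, put
$$q_{n+1}=k_nl_nq_n^2,\qquad p_{n+1}=p_nq_nk_nl_n+1.$$
A *preword* is a sequence $(y_0,\dots,y_{k_n-1})$ of $n$-words. The $(n+1)$-words are the images of a chosen set of prewords under
$$\mathcal C_n(y_0,\dots,y_{k_n-1})=\prod_{i=0}^{q_n-1}\ \prod_{k=0}^{k_n-1}\mathsf b^{\,q_n-j_i}\,y_k^{\,l_n-1}\,\mathsf e^{\,j_i}.$$
Here $\mathsf b,\mathsf e$ are spacer symbols, and $j_i\in[0,q_n)$ is $p_n^{-1}i$ modulo $q_n$.

We use these facts from [FW1] and [FW2, §3]. Suppose that $l_n>2q_n$ and $\sum1/l_n<\infty$. Suppose also that each $n$-word occurs equally often in every chosen preword, and that the prewords are uniquely readable: none occurs at a nontrivial offset in a concatenation of two. Then:

- The resulting subshift has a unique non-atomic invariant probability, which is ergodic.
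- Almost every point is an increasing union of the $n$-words containing its origin, for $n$ large. The $n$-words cover a proportion $\prod_{i\ge n}(1-1/l_i)$ of its coordinates.
- The positions of these words define a factor isomorphic to the irrational rotation by $\lim p_n/q_n$.

**Construction.** We use two words $u_n^0,u_n^1$ at each stage, as in generalized Morse sequences [Ke]. Put $l_n=4q_n$. Then $\sum1/l_n\le1/3$, so $\prod(1-1/l_n)\ge2/3$.

At stage $n$, put $r=l_nq_n$ and $J=(n+4)r$. Let $z$ be the concatenation of the strings $\beta(w)$ over all $w\in W_J$. Set
$$\pi=0^R1^R\,0z1,\qquad R=|z|+3,\qquad k_n=|\pi|=3|z|+8.$$
The two prewords are $\pi$ and its bitwise complement, with $u_n^0,u_n^1$ substituted for $0,1$. Their images under $\mathcal C_n$ are $u_{n+1}^0$ and $u_{n+1}^1$.

Every bit of $\beta(w)$ is uniform when $w$ is, so $\pi$ is balanced. In a concatenation of two prewords, the patterns $0^R1^R$ and $1^R0^R$ occur only at the two beginnings. Indeed, the tail $0z1$ is shorter than $R$, starts a new run, and contains both symbols. So the prewords are uniquely readable, and the facts above apply.

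The words $u_{n+1}^0$ and $u_{n+1}^1$ have opposite $n$-words in every position. Once the positions are known, the type of one word containing the origin therefore determines the point. Exchanging 0 and 1 preserves the measure, by uniqueness. So the system is an ergodic two-point extension of the rotation.

**Towers.** Let $P$ be the partition by the symbol at the origin. Put $v_0=(u_n^0)^{l_n-1}$ and $v_1=(u_n^1)^{l_n-1}$. These strings differ in $r\prod_{i\le n}(1-1/l_i)\ge2r/3$ places.

For each $i<q_n$, the $i$th factor in the outer product defining $u_{n+1}^0$ spells $\pi$ by copies of $v_0$ and $v_1$ that start $r$ apart. For each $w$, mark the start of the copy spelling the first bit of $\beta(w)$. The intervals of length $rn_J$ beginning at these marks are disjoint. They stay inside the $i$th factor, because $z$ is followed by another symbol of $\pi$.

Let $B_w$ be the set of points whose origin is at a mark for $w$ in an occurrence of $u_{n+1}^0$. Every $w$ has exactly $q_n$ marks, so these sets have equal measure. The marked intervals cover a proportion $|z|/k_n\ge1/4$ of $u_{n+1}^0$. Occurrences of that word cover measure at least $1/3$.

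We have obtained $(J,r)$-towers with $c=1/12$ and $J/r=n+4$. Lemma 6 completes the proof. ∎

## References

[AK] D. V. Anosov, A. B. Katok, *New examples in smooth ergodic theory. Ergodic diffeomorphisms*, Trudy Moskov. Mat. Obšč. 23 (1970).

[Be] M. Benhenda, *An uncountable family of pairwise non-Kakutani equivalent smooth diffeomorphisms*, J. Anal. Math. 127 (2015).

[B+] J. Buzzi, N. Chandgotia, M. Foreman, S. Gao, F. García-Ramos, A. Gorodetski, F. Le Maître, F. Rodriguez Hertz, M. Sabok, *Open questions in descriptive set theory and dynamical systems*, arXiv:2305.00248.

[CS] W. Craig, B. Simon, *Log Hölder continuity of the integrated density of states for stochastic Jacobi matrices*, Comm. Math. Phys. 90 (1983).

[FW1] M. Foreman, B. Weiss, *A symbolic representation for Anosov–Katok systems*, arXiv:1508.00627.

[FW2] M. Foreman, B. Weiss, *From odometers to circular systems: a global structure theorem*, arXiv:1703.07093.

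[GK] M. Gerber, P. Kunde, *Non-classifiability of ergodic flows up to time change*, arXiv:2109.06086.

[Ha] P. R. Halmos, *Lectures on Ergodic Theory*, Chelsea, 1960.

[Ke] M. Keane, *Generalized Morse sequences*, Z. Wahrsch. Verw. Gebiete 10 (1968).

[Ku] A. G. Kushnirenko, *An upper bound for the entropy of a classical dynamical system*, Dokl. Akad. Nauk SSSR 161 (1965).

[LT] D. Lind, J.-P. Thouvenot, *Measure-preserving homeomorphisms of the torus represent all finite entropy ergodic transformations*, Math. Systems Theory 11 (1977).

[ORW] D. Ornstein, D. Rudolph, B. Weiss, *Equivalence of measure preserving transformations*, Mem. Amer. Math. Soc. 262 (1982).

[OS] D. Ornstein, M. Smorodinsky, *Ergodic flows of positive entropy can be time changed to become K-flows*, Israel J. Math. 26 (1977).

[Ti] S. Tikhomirov, *Hölder shadowing on finite intervals*, Ergodic Theory Dynam. Systems 35 (2015).

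[Wy] A. D. Wyner, *The common information of two dependent random variables*, IEEE Trans. Inform. Theory 21 (1975).
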